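# Non-rational fibres of Fano fibrations: the sharp genus bound and bounded irrationality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every component of a fibre of a terminal del Pezzo fibration is birationally ruled over a curve of genus at most 4. This answers a question of Blanc, and we find the sharp bound in each degree. In all dimensions, we prove the conjecture of Birkar and Loginov on the irrationality of degenerations of klt Fano varieties over curves, with no boundedness assumption on the general fibre.

## 1. Introduction

We work over $\mathbb C$. A *contraction* is a projective surjective morphism of normal quasi-projective varieties with connected fibres. The *degree of irrationality* $\operatorname{irr}(V)$ is the least degree of a dominant rational map $V\dashrightarrow\mathbb P^{\dim V}$.

### Previous results

A component $F$ of a fibre of a del Pezzo fibration $X\to Z$ is birational to $C\times\mathbb P^1$ for a smooth projective curve $C$. For terminal Gorenstein Mori fibre spaces, Loginov [Lo] showed that $g(C)\le1$. He gave non-Gorenstein terminal examples with $g(C)=2,3,4$, and recorded Blanc's question whether $g(C)>4$ can occur [Lo, Question 1.6]. See also [BCDP, Question 4.6].

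Suppose that the fibre is irreducible and $(X,tF)$ is lc. Birkar and Loginov [BL] bounded the gonality of $C$ in terms of $t$, and its genus when $t>1/2$. They asked whether, in every dimension, such a divisor is birationally fibred in rationally connected varieties over a variety of bounded degree of irrationality. This is [BL, Question 1.4]; its form for degenerations over curves is [BQ1, Question 1.2].

Birkar and Qu [BQ1] proved this over curves when the general fibre is $\epsilon$-lc, with bounds depending on $\epsilon$. Their work, which builds on [Bi3], also bounds the genus in Blanc's question, by a constant that is not made explicit.

### New results

**Theorem A.** *Let $f\colon X\to Z$ be a contraction from a threefold with canonical singularities to a curve, with $-K_X$ nef and big over $Z$. Let $d$ be the anticanonical degree of the general fibre. Let $F$ be a component of a fibre, birational to $C\times\mathbb P^1$, and put $g=g(C)$. Then*
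$$g\le4\ \text{ if } d=1,\qquad g\le3\ \text{ if } d=2,\qquad g\le1\ \text{ if } d\ge3 .$$
*If $X$ is terminal and $-K_X$ is ample over $Z$, then $g=0$ for $d\ge5$. All these bounds are attained.*

So the answer to Blanc's question is no. We do not assume $\mathbb Q$-factoriality or relative Picard number one. The theorem holds because the curve $C$ forces torsion in the monodromy.

**Theorem A′.** *In the setting of Theorem A, let $S$ be the minimal resolution of a nearby general fibre, and let $\sigma$ be the monodromy on $H^2(S,\mathbb Z)$ around $f(F)$. Assume either that $g\ge2$, or that $X$ is terminal and $-K_X$ is ample over $Z$. Then $\operatorname{coker}(\sigma-1)$ contains $(\mathbb Z/a)^{2g}$ for some $a\ge2$.*

Our second main result holds in every dimension.

**Theorem B.** *For $n\in\mathbb N$ and $t>0$ there is a constant $c(n,t)$ with the following property. Let $X\to Z$ be a contraction with rationally connected general fibre, $\dim X\le n$ and $\dim Z\le1$. Let $(X,B)$ be an lc pair with $K_X+B\sim_{\mathbb R,Z}0$. If a component $D$ of $B$ has coefficient at least $t$ and maps to a point of $Z$, then $\operatorname{irr}(D)\le c(n,t)$.*

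**Corollary C.** *Let $X\to Z$ be a klt Fano fibration over a curve, with $\dim X=n$. If $F$ is the reduction of an irreducible fibre and $(X,tF)$ is lc, then $\operatorname{irr}(F)\le c(n,t)$.*

Indeed, klt Fano varieties are rationally connected [Zh], and one takes $B=tF+H$ for a general $H\sim_{\mathbb Q,Z}-K_X$.

This answers [BQ1, Question 1.2] in full, and [BL, Question 1.4] when $\dim Z\le1$. The conclusion is stronger than was asked, since it bounds the irrationality of $D$ itself, and the Fano type hypothesis is weakened to rational connectedness. Theorem 3.1 is a relative version over any base. We do not settle [BL, Question 1.4] for $\dim Z\ge2$.

**Sources of ideas.** Ordering the components of a fibre by perturbed discrepancies goes back to Kollár [Ko2], Hacon–McKernan [HM] and Hogadi–Xu [HX]. Theorem A′ is an analogue of the Bogomolov–Prokhorov formula [BP] for an automorphism of prime order fixing a curve. In Section 3, combining complements with toroidal models is the idea of [BQ1], and induction through Mori fibre spaces is used for Stein degrees in [BQ2]. What we add there is an estimate for residue field extensions of valuations, which multiplies along a tower of fibrations.

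## 2. Proof of Theorems A and A′

We may assume $g\ge1$. Put $o=f(F)$. We take $Z$ affine and shrink it around $o$ freely; in particular $o$ is a principal divisor.

### 2.1. Weights

Choose an effective $\mathbb Q$-Cartier divisor $G$ with $-K_X-G$ ample, taking $G=0$ if $-K_X$ is ample. Choose a log resolution $\mu\colon Y\to X$ of $(X,G+f^*o)$ and an effective exceptional $\mathbb Q$-divisor $E$ such that $\mu^*(-K_X-G)-E$ is ample. Put $\pi=f\mu$, which we may assume smooth away from $o$. Write
$$\pi^*o=\sum m_iE_i,\qquad N=\sum E_i,\qquad K_Y+\Delta^0=\mu^*K_X .$$
The log discrepancies $A_i=1-\operatorname{coeff}_{E_i}\Delta^0$ are at least $1$. Let $E_k$ be the strict transform of $F$.

For general rational numbers $0<\epsilon_i\ll\epsilon\ll1$, with $\epsilon_k$ the largest of the $\epsilon_i$, put
$$\Delta=\Delta^0+\epsilon(\mu^*G+E)+\sum\epsilon_iE_i,\qquad w_i=\frac{1-\operatorname{coeff}_{E_i}\Delta}{m_i}.$$
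The weights $w_i$ are positive and distinct. Number the components so that $w_1<w_2<\cdots$. Then:

- **(P1)** $-(K_Y+\Delta)$ is ample, $\mu_*\Delta\ge0$, and all coefficients of $\Delta$ are less than $1$.
- **(P2)** If $i<j$, then $A_i/m_i\le A_j/m_j$.
- **(P3)** If $-K_X$ is ample, no non-exceptional $E_i$ has both $i<k$ and $m_i=m_k$.

Put $\Theta_i=\Delta+w_i\pi^*o$. Then $-(K_Y+\Theta_i)$ is ample and
$$\operatorname{coeff}_{E_j}\Theta_i=1+m_j(w_i-w_j).\tag{1}$$

Each $E_i$ is uniruled, being a component of a degeneration of rational surfaces [Ko1, IV.1]. So it is birational to $C_i\times\mathbb P^1$; put $g_i=g(C_i)$. If $g_i>0$, let $\phi_i\colon E_i\to C_i$ be the ruling and $\ell_i$ its general fibre. A curve on such an $E_i$ is irrational exactly when it dominates $C_i$.

A *double curve* is a component of some $E_i\cap E_j$ with $i\ne j$.

### 2.2. The irrational components form a forest

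**Lemma 2.1** (cf. [HX]). *The surface $E_1$ is rational.*

*Proof.* Obtain $\Theta^+$ from $\Theta_1$ by raising the negative horizontal coefficients to $0$, and strictly raising the coefficient of each $E_j$ with $j\ge2$ to a number in $(0,1)$. For a general effective $H\sim_{\mathbb Q}-(K_Y+\Theta_1)$, the pair $(Y,\Theta^++H)$ is plt, and
$$K_Y+\Theta^++H\sim_{\mathbb Q}J:=\Theta^+-\Theta_1\ge0 .$$
Run its MMP over $Z$, and mark the resulting minimal model and its divisors by primes. Only components of $J$ are contracted, so $E_1$ survives.

On a general fibre $J$ is $\mu$-exceptional, so the nef divisor $J'$ has no horizontal part. Since it does not contain $E_1'$, it is zero. Hence $E_1'$ supports the whole fibre and $E_1'\sim_{\mathbb Q}0$.

As $H'$ is big, we can therefore write $H'\sim_{\mathbb Q}H_1+H_2$, with $H_1$ ample and $H_2\ge0$ not containing $E_1'$. For small $\delta>0$, the pair $(Y',\Theta^{+\prime}+(1-\delta)H'+\delta H_2)$ is plt and has anti-ample log canonical divisor. By adjunction $E_1'$ is a klt log del Pezzo surface, so it is rational. ∎

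**Lemma 2.2.** *If $g_i>0$, then $E_j\cdot\ell_i>0$ for some $j<i$.*

*Proof.* We have $i\ge2$ by Lemma 2.1. By (1) and (P1),
$$L:=E_i-\lfloor\Theta_i\rfloor=Q-P,$$
where $P$ and $Q$ are effective without common components, $\operatorname{Supp}P=E_1\cup\dots\cup E_{i-1}$, and $Q$ is $\mu$-exceptional and does not contain $E_i$.

Kawamata–Viehweg vanishing gives $H^1(Y,L-E_i)=0$, so $H^0(Y,L)\to H^0(E_i,L)$ is surjective. A section of $L$ is a rational function that is regular on $X$, so it comes from $Z$. It vanishes on $E_1$, hence at $o$, hence on $E_i$. Thus $H^0(E_i,L)=0$.

The divisor $L|_{E_i}-K_{E_i}-\{\Theta_i\}|_{E_i}$ is ample. So $L\otimes\phi_i^*\eta$ has no higher cohomology on $E_i$, for every $\eta\in\operatorname{Pic}^0(C_i)$. Its Euler characteristic does not depend on $\eta$, so all its cohomology vanishes.

By the Leray spectral sequence, the sheaves $R^q\phi_{i*}L\otimes\eta$ have no cohomology either. The Fourier–Mukai transform on the Jacobian of $C_i$ is an equivalence [Mu], so $R^q\phi_{i*}L=0$ for all $q$. Hence $L\cdot\ell_i=-1$, and $P\cdot\ell_i=Q\cdot\ell_i+1>0$. ∎

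For each $i$ with $g_i>0$, choose $p(i)<i$ and a double curve $\Gamma_i\subset E_i\cap E_{p(i)}$ dominating $C_i$.

**Lemma 2.3.** *The curves $\Gamma_i$ are the only irrational double curves.*

*Proof.* We have $R^2\pi_*\mathcal O_Y=0$, by rationality of the singularities of $X$ and vanishing on $X$. The fibres have dimension two, so $H^2(N,\mathcal O_N)=0$.

Consider the spectral sequence of the resolution of $\mathcal O_N$ by the structure sheaves of components, double curves and triple points. It shows that the cokernel of
$$\bigoplus_iH^1(\mathcal O_{E_i})\to\bigoplus_\Gamma H^1(\mathcal O_\Gamma)$$
is a subquotient of $H^2(\mathcal O_N)$. Thus $\sum_\Gamma g(\Gamma)\le\sum_ig_i$. The curves $\Gamma_i$ are distinct and $g(\Gamma_i)\ge g_i$, so they exhaust the left side. ∎

Call $p(i)$ the *parent* of $i$, and $i$ a *child* of $p(i)$. Children are always irrational, and a chain of parents ends at a rational component.

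### 2.3. Multiplicities

For $g_i>0$, let $T_i$ consist of $i$ and all its descendants. Put
$$e_i=\gcd\{m_j:j\in T_i\},\qquad s_i=m_im_{p(i)}(w_i-w_{p(i)})>0 .$$
Call a child $j$ of $i$ *special* if $e_j<m_i$.

**Lemma 2.4.** *Let $g_i>0$.*

*(a) The map $\Gamma_i\to C_i$ is an isomorphism, $e_i$ divides $m_{p(i)}$, and $s_i\le e_i$.*

*(b) The index $i$ has at most one special child. If it has none, then $e_i=m_i$. If $j$ is one, then $e_i=e_j$ and $\Gamma_j\to C_i$ is an isomorphism.*

*Proof.* We use descending induction on $i$. Put $\delta_j=E_j\cdot\ell_i$. By Lemma 2.3, for $j\ne i$ this is nonzero only when $j$ is the parent or a child of $i$. It is then the degree over $C_i$ of the corresponding irrational double curve.

A horizontal component of $\Delta$ with negative coefficient is $\mu$-exceptional. All components of its fibres over $Z$ are therefore rational curves, so it misses $\ell_i$. Since $(K_Y+\Theta_i)\cdot\ell_i<0$ and $(K_Y+E_i)\cdot\ell_i=-2$, formula (1) gives
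$$\delta_{p(i)}\Big(1+\frac{s_i}{m_i}\Big)+\sum_{p(j)=i}\delta_j\Big(1-\frac{s_j}{m_i}\Big)<2.\tag{2}$$

By induction, each child $j$ satisfies $s_j\le e_j$ and $e_j\mid m_i$. So all terms of the sum are nonnegative, and $\delta_{p(i)}=1$. The relation $\sum_jm_j\delta_j=0$ now shows that $e_i\mid m_{p(i)}$.

A special child $j$ has $s_j\le e_j\le m_i/2$, so it contributes at least $\delta_j/2$ to (2). Hence there is at most one, and it has $\delta_j=1$. In that case $e_i=e_j$, and (2) gives $s_i<s_j\le e_i$. If there is none, then $e_i=m_i$, and (2) gives $s_i<m_i$. ∎

From now on we assume the hypotheses of Theorem A′.

**Lemma 2.5.** *Every ancestor $j$ of $k$ has $m_j>m_k$.*

*Proof.* Since $A_k=1$, property (P2) gives $m_j\ge A_jm_k\ge m_k$. Suppose that $m_j=m_k$. Then $A_j=1$. If $X$ is terminal, this means that $E_j$ is not exceptional, which contradicts (P3) when $-K_X$ is ample.

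It remains to exclude $g\ge2$. Since $j\le p(k)<k$, property (P2) gives $A_{p(k)}/m_{p(k)}=1/m_k$. So both $E_k$ and $E_{p(k)}$ have coefficient $1$ in the crepant pullback of $(X,\frac1{m_k}f^*o)$.

Let $F'$ be the minimal resolution of the normalisation of $F$. Adjunction for this pair gives an effective divisor $\Delta'$ on $F'$ with $K_{F'}+\Delta'\equiv K_X|_{F'}$. The morphism $E_k\to F'$ contracts only rational curves. So $\Gamma_k$ maps birationally onto a component $\Gamma'$ of $\Delta'$ of coefficient $1$. Therefore
$$2g-2\le(K_{F'}+\Gamma')\cdot\Gamma'\le(K_{F'}+\Delta')\cdot\Gamma'\le0,$$
a contradiction. ∎

Let $b$ be the last irrational index in the chain $k,p(k),p(p(k)),\dots$, so that $E_{p(b)}$ is rational. Every irrational $i$ in this chain satisfies $e_i\le m_k<m_{p(i)}$, so it is a special child. By Lemma 2.4,
$$C_b\cong C,\qquad a:=m_{p(b)}/e_b\ \text{ is an integer at least }2 .$$

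For $j\in T_b$, composing the maps $C_j\cong\Gamma_j\to C_{p(j)}$ gives a finite map $\psi_j\colon C_j\to C_b$. Following special children from $b$ for as long as possible, we find $j_0\in T_b$ such that
$$m_{j_0}=e_b\quad\text{and}\quad\psi_{j_0}\text{ is an isomorphism.}\tag{3}$$

### 2.4. Proof of Theorem A′

Let $U\subset Y$ be the preimage of a small disc around $o$; it retracts onto $N$. Let $U^*=U\setminus N$, and let $S'$ be a fibre of $U^*$. The Wang sequence gives
$$H^2(U^*,\mathbb Z)=H^2(S',\mathbb Z)^\sigma,\qquad H^3(U^*,\mathbb Z)=\operatorname{coker}\big(\sigma-1\mid H^2(S',\mathbb Z)\big).$$
The module $H^2(S',\mathbb Z)$ is the direct sum of $H^2(S,\mathbb Z)$ and the permutation module on the exceptional classes of $S'\to S$. A permutation module has torsion-free coinvariants. So it suffices to find $(\mathbb Z/a)^{2g}$ in $H^3(U^*,\mathbb Z)$.

By duality $H^3(U,U^*)=H_3(N)$, which gives an exact sequence
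$$H^2(U)\to H^2(U^*)\to H_3(N)\xrightarrow{\ q\ }H^3(N)\to H^3(U^*).$$
Here $q$ induces the intersection pairing of $3$-cycles in $U$. Over $\mathbb Q$ the first map is surjective, by the local invariant cycle theorem. So $q_{\mathbb Q}$ is injective, and hence bijective by comparing dimensions.

The map $q_{\mathbb Q}$ is a morphism of mixed Hodge structures from $H_3(N)(-3)$, which has weights $\ge3$, to $H^3(N)$, which has weights $\le3$. Thus $H^3(N,\mathbb Q)$ is pure of weight $3$, and it injects into $\bigoplus H^3(E_i,\mathbb Q)$. Dually, the map
$$\bigoplus H_3(E_i,\mathbb Z)\to H_3(N,\mathbb Z)$$
has finite cokernel.

This map is also injective with torsion-free cokernel. To see this, add the components one at a time and use Mayer–Vietoris: a curve has $H_3=0$ and torsion-free $H_2$. So the map is an isomorphism, and Poincaré duality on the $E_i$ gives
$$\mathsf H:=H_3(N,\mathbb Z)=\bigoplus_{g_i>0}H^1(C_i,\mathbb Z).$$
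The intersection pairing on $\mathsf H$ is nondegenerate. The finite group $\operatorname{coker}q\subset H^3(U^*,\mathbb Z)$ surjects onto $\mathsf H^\vee/\mathsf H$.

For $\alpha\in H^1(C_b,\mathbb Z)$, define
$$\xi(\alpha)=\sum_{j\in T_b}\frac{m_j}{e_b}\,\psi_j^*\alpha\in\mathsf H .$$
We pair this with a class $\beta\in H^1(C_i,\mathbb Z)$. Classes on distinct components pair by integrating their product over the common double curves, and rational double curves contribute zero. By Lemma 2.3, $\langle\xi(\alpha),\beta\rangle=0$ if $i\notin T_b$.

For $i,j\in T_b$ we have
$$\langle\psi_j^*\alpha,\beta\rangle=(E_j\cdot\ell_i)\int_{C_i}\psi_i^*\alpha\cup\beta .$$
For $j\ne i$, this holds because $\psi_i\phi_i$ and $\psi_j\phi_j$ agree on any common irrational double curve. For $j=i$ it is the self-intersection formula.

Since $\pi^*o\cdot\ell_i=0$, the sum $\sum_{j\in T_b}m_jE_j\cdot\ell_i$ is $0$ for $i\in T_b\setminus\{b\}$ and is $-m_{p(b)}$ for $i=b$. Therefore
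$$\langle\xi(\alpha),\beta\rangle=\begin{cases}-a\displaystyle\int_{C_b}\alpha\cup\beta&\text{if }i=b,\\[4pt] 0&\text{otherwise.}\end{cases}$$

Thus $\xi(\alpha)/a\in\mathsf H^\vee$. By (3), this element lies in $\mathsf H$ if and only if $\alpha$ is divisible by $a$. We obtain an injection
$$(\mathbb Z/a)^{2g}\cong H^1(C_b,\mathbb Z)/a\hookrightarrow\mathsf H^\vee/\mathsf H .$$
A subquotient of a finite abelian group is isomorphic to a subgroup. This proves Theorem A′. ∎

### 2.5. Proof of Theorem A

The surface $S$ is a weak del Pezzo surface of degree $d$. The monodromy $\sigma$ is an isometry of the unimodular lattice $\Lambda=H^2(S,\mathbb Z)$ fixing $K_S$. If $d\ge7$, such an isometry permutes a basis, so $\operatorname{coker}(\sigma-1)$ is torsion-free.

If $d\le6$, then $\sigma$ lies in the Weyl group of $K_S^\perp$ [Ma, Ch. IV]. This root lattice is $E_8,E_7,E_6,D_5,A_4,A_2+A_1$ for $d=1,\dots,6$. By [Ca, §2], $\sigma$ is a product of reflections in linearly independent roots $r_1,\dots,r_h$, where $h\le9-d$. Let $M$ be their span and $\overline M$ its saturation.

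We have $(\sigma-1)x=\sum c_ir_i$, where $(c_i)$ is obtained from $(x\cdot r_i)$ by a unitriangular integer matrix. So $\sigma-1$ factors as $\Lambda\to M^\vee\cong M\subset\Lambda$. By unimodularity, the image of the first map has index $[\overline M:M]$. Hence
$$|\operatorname{coker}(\sigma-1)_{\rm tors}|=[\overline M:M]^2\le|\operatorname{disc}M|\le2^{9-d},$$
where the last step is Hadamard's inequality. Theorem A′ now gives $g\le4$ for $d=1$, and $g\le3$ for $d=2$.

By the Borel–de Siebenthal–Dynkin classification, the non-saturated root sublattices of $E_6$ are $4A_1$, $A_3+2A_1$ and $A_5+A_1$, of index $2$, and $3A_2$, of index $3$. Since $D_5\subset E_6$ is saturated, the torsion has order at most $9$ for $d=3,4$. So $g\le1$ in these degrees.

In type $A$ every root sublattice is saturated, so there is no torsion for $d\ge5$. Theorem A′ then gives $g\le1$, and $g=0$ in the terminal ample case.

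*Sharpness.* The following families over $\mathbb A^1_\tau$, with general $f_i$ and $q_i$, are terminal and have relatively ample anticanonical divisor (see [Lo]). Each central fibre is a cone over a smooth curve of genus $g$.

| $d$ | Equations | Ambient space | $g$ |
|---|---|---|---|
| 1 | $\tau w^2=f_6(x,y,z)$ | $\mathbb P(1,1,2,3)$ | 4 |
| 2 | $\tau w^2=f_4(x,y,z)$ | $\mathbb P(1,1,1,2)$ | 3 |
| 3 | $\tau w^3=f_3(x,y,z)$ | $\mathbb P^3$ | 1 |
| 4 | $\tau w^2=q_1(x_0,\dots,x_3),\ q_2(x_0,\dots,x_3)=0$ | $\mathbb P^4$ | 1 |

For $d\ge5$, take a smooth del Pezzo surface $S$ of degree $d$ and a smooth curve $C\in|-K_S|$. The blow-up of $S\times\mathbb A^1$ along $C\times\{0\}$ has nef and big anticanonical divisor over $\mathbb A^1$, and its exceptional divisor has $g=1$. ∎

## 3. Proof of Theorem B

### 3.1. A relative statement

For a finitely generated field extension $L/K$, let $\operatorname{irr}(L/K)$ be the least degree of $L$ over a purely transcendental extension of $K$. For $K\subset L\subset L'$ we have
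$$\operatorname{irr}(L'/K)\le\operatorname{irr}(L'/L)\operatorname{irr}(L/K).\tag{4}$$

Write $\kappa(v)$ for the residue field of a valuation $v$. Given a contraction $X\to T$ and a valuation $v$ of $\mathbb C(X)$, write $v_T$ for its restriction to $\mathbb C(T)$. If $v$ is divisorial, then $v_T$ is trivial or divisorial. We always normalise divisorial valuations to have value group $\mathbb Z$.

A *CY structure* on a contraction $X\to Z$ is a generalised lc pair $(X,B+\mathbf M)$ over $Z$, in the sense of [BZ], with rational data, $B\ge0$ and $K_X+B+\mathbf M_X\sim_{\mathbb Q,Z}0$. Let $A$ denote its log discrepancy function. Call a valuation $v$ of $\mathbb C(X)$ *$t$-admissible* if it is trivial, or if it is divisorial with a centre on $X$ and $A(v)\le1-t$.

**Theorem 3.1.** *Let $X\to Z$ be a contraction with rationally connected general fibre and a CY structure, where $\dim X\le n$. For every $t$-admissible $v$, the number $\operatorname{irr}(\kappa(v)/\kappa(v_Z))$ is bounded in terms of $n$ and $t$ alone.*

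This implies Theorem B. The lc boundaries $B'$ supported on $B$ with $K_X+B'\sim_{\mathbb R,Z}0$ form a rational polytope, so after halving $t$ we may assume that $B$ is rational. Then take $v=\operatorname{ord}_D$. Since $\dim Z\le1$ and $D$ maps to a point, $\kappa(v_Z)=\mathbb C$.

Besides the MMP [BCHM], we use four known results.

**(I) Boundedness** [Bi2]. Terminal Fano varieties of a given dimension form a bounded family.

**(II) Complements** [Bi1, Theorems 1.7 and 1.8]. Fix $n$ and a finite set of rational coefficients. There is an integer $q$ with the following property. Let $(X,B)$ be lc with these coefficients and $\dim X\le n$. Suppose that $X$ is of Fano type over $T$ and $-(K_X+B)$ is nef over $T$. Then over a neighbourhood of any given point of $T$ there is $B^+\ge B$ with $(X,B^+)$ lc and $q(K_X+B^+)\sim0$.

**(III) Canonical bundle formula** [Fi], [FS, §2]. Given contractions $X\to T\to Z$, a CY structure on $X\to Z$ induces one on $T\to Z$. For a divisorial valuation $w$ over $T$, its log discrepancy is the infimum of $A(v)/e(v/w)$ over the divisorial $v$ with $v_T=w$. Here $e$ is the ramification index. In particular, if $v$ is $t$-admissible, so is $v_T$.

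**(IV) Toroidalisation** [ADK, Theorem 1.1]. Let $\mathcal X\to H$ be a dominant morphism of projective varieties and $\mathcal G\subsetneq\mathcal X$ a closed subset. There are projective birational morphisms $\mathcal Y\to\mathcal X$ and $\overline H\to H$, and a compatible toroidal morphism of snc pairs $(\mathcal Y,\mathcal D)\to(\overline H,\partial)$, such that $\mathcal Y\setminus\mathcal D$ embeds as an open subset of $\mathcal X\setminus\mathcal G$.

### 3.2. One Mori fibre space

**Proposition 3.2.** *Let $X\to T$ be a $\mathbb Q$-factorial terminal Mori fibre space with a CY structure and $\dim X\le n$. For every $t$-admissible $v$, the number $\operatorname{irr}(\kappa(v)/\kappa(v_T))$ is bounded in terms of $n$ and $t$.*

*Proof.* We may assume that $t$ is rational. Put $L=\mathbb C(X)$, $K=\mathbb C(T)$ and $r=\dim X-\dim T$. For a nonzero rational $q$-canonical form $\omega$ and a prime divisor $P$ on a normal model of $L$, put
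$$A_\omega(P)=1+\tfrac1q\operatorname{ord}_P\omega .$$

**Step 1: a pluricanonical form of bounded index.** Suppose that $v$ is divisorial. For small rational $\epsilon>0$, consider the generalised pair with boundary $(1-\epsilon)B$ and nef part $(1-\epsilon)\mathbf M+\epsilon\overline{(-K_X)}$. It is generalised klt, and its nef part is nef and big over $T$ on a resolution. Replace that part by a suitable effective representative and push down. This gives a klt pair $(X,\Delta)$ with
$$K_X+\Delta\sim_{\mathbb Q,T}0,\qquad A_{X,\Delta}(v)\le1-t/2 .$$

Let $X_1\to X$ be a $\mathbb Q$-factorial model extracting only the divisor $D$ of $v$; if $D$ lies on $X$, take $X_1=X$. Then $X_1$ is of Fano type over $T$, and the crepant boundary $\Delta_1$ satisfies $\Delta_1\ge\frac t2D$.

Run the MMP over $T$ for
$$-(K_{X_1}+\tfrac t2D)\sim_{\mathbb Q,T}\Delta_1-\tfrac t2D\ge0 .$$
It ends with a klt pair $(X_2,\frac t2D_2)$ whose log canonical divisor is anti-nef. Apply (II) at a closed point in the closure of the centre of $v_T$, and shrink $T$ around that point. This MMP does not increase the log discrepancies of $(X_1,\frac t2D)$. So the crepant transform of the complement on $X_1$ is at least $\frac t2D$.

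Pushing down to $X$, we obtain an lc pair $(X,B^+)$ and a $q$-canonical form $\omega$ with divisor $-qB^+$, where $q$ depends only on $n$ and $t$. It satisfies
$$A_\omega(P)\ge0\ \text{ for all }P\text{ with a centre on }X,\qquad A_\omega(v)<1.\tag{5}$$
Let $G$ be the support of $B^+$ on the generic fibre $X_K$. If $v$ is trivial, put $G=\emptyset$.

**Step 2: finitely many toroidal charts.** By (I), a bounded multiple of $-K_{X_K}$ embeds $X_K$, over $K$, with bounded degree in a projective space of bounded dimension. The degree of $G$ is also bounded, because $qB^+$ is integral and linearly equivalent to $-qK_X$.

Using Hilbert schemes, we see that $(X_K,G)$ is the pullback, along a $K$-point of $H$, of a family $(\mathcal X,\mathcal G)\to H$. This family is of finite type over $\mathbb C$, depends only on $n$ and $t$, and $\mathcal X\to H$ has geometrically integral fibres.

Apply (IV) to compactifications and use Noetherian induction. We obtain a finite stratification of $H$ and, for each stratum $H^\circ$, a toroidal morphism of projective snc pairs $(\mathcal Y,\mathcal D)\to(\overline H,\partial)$ such that:

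- $H^\circ$ is open in $\overline H\setminus\partial$;
- over $H^\circ$, the fibres of $\mathcal Y$ are resolutions of those of $\mathcal X$;
- over $H^\circ$, the variety $\mathcal Y\setminus\mathcal D$ is an open subset of $\mathcal X\setminus\mathcal G$.

The sheaf $\Omega^1_{\mathcal Y/\overline H}(\log)$ is locally free of rank $r$. Cover $\mathcal Y$ by finitely many open sets $W$ on which it has a basis $d\log x_1,\dots,d\log x_r$, with the $x_i$ units on $W\setminus\mathcal D$. Each map
$$W\setminus\mathcal D\to\overline H\times\mathbb G_m^r$$
given by the projection and the $x_i$ is étale. Let $c_1$ bound the cardinalities of the geometric fibres of these finitely many maps. It depends only on $n$ and $t$.

Fix the stratum containing our $K$-point. For every chart meeting the fibre $\mathcal Y_K$ we have
$$[L:K(x_1,\dots,x_r)]\le c_1.\tag{6}$$
This proves the proposition for trivial $v$. From now on $v$ is divisorial.

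**Step 3: a logarithmic volume form with a pole along $v$.** Let $R\subset K$ be the valuation ring of $v_T$.

- If $v_T$ is divisorial, give $\operatorname{Spec}R$ the log structure of its closed point. Let $u_1$ be a uniformiser, and let $u_2,\dots,u_s$ lift a transcendence basis of $\kappa(v_T)/\mathbb C$.
- If $v_T$ is trivial, then $R=K$. Use the trivial log structure, and let $u_1,\dots,u_s$ be a transcendence basis of $K/\mathbb C$.

In both cases the forms $d\log u_i$ are a basis of $\Omega^1_{R/\mathbb C}(\log)$.

By properness the $K$-point extends to $\operatorname{Spec}R\to\overline H$. This is a morphism of log schemes, because the generic point avoids $\partial$. Let $Y$ be the base change of $\mathcal Y$ in the category of fine saturated log schemes. It is proper and log smooth over $R$, hence log regular and normal [Ka, Theorems 8.2 and 4.1]. It is a model of $L$ with generic fibre $\mathcal Y_K$. Its reduced boundary $\Sigma$ consists of the closure of $\mathcal D_K$ and, if $R\ne K$, the special fibre.

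Log differentials commute with this base change. So, over a chart $W$, the line bundle $\mathcal O_Y(K_Y+\Sigma)$ is generated by
$$\eta=d\log u_1\wedge\dots\wedge d\log u_s\wedge d\log x_1\wedge\dots\wedge d\log x_r .$$

We claim that $\omega$ is a regular section of $q(K_Y+\Sigma)$. The valuation ring of a component of $\Sigma$ contains $R$, so that component has a centre on $X$. By (5), $\omega$ has a pole of order at most $q$ along it. Every other prime divisor of $Y$ meets $\mathcal Y_K\setminus\mathcal D_K\subset X_K\setminus G$, where $\omega$ has no poles. The claim follows by normality.

The valuation $v$ has a centre on $Y$. Choose a chart containing its image. There $\omega=h\eta^{\otimes q}$ with $h$ regular, so
$$A_\eta(v)\le A_\omega(v)<1 .$$
As $\eta$ is a wedge of logarithmic differentials, $A_\eta(v)$ is a nonnegative integer. So it is zero, and $\eta$ has a simple pole along $v$.

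**Step 4: the residue field.** Let $\Lambda\subset L^*$ be the free abelian group generated by $x_1,\dots,x_r$, together with $u_1$ if $v_T$ is divisorial. Since $\eta$ has a pole, $v$ is nonzero on $\Lambda$. Choose a basis $y_0,\dots,y_l$ of $\Lambda$ with $v(y_0)\ne0$ and $v(y_i)=0$ for $i\ge1$.

Let bars denote residue classes. The residue of $\eta$ along $v$ is $\pm v(y_0)$ times the wedge of the $d\log\bar y_i$, for $i\ge1$, and the $d\log\bar u_j$, for those $u_j$ that are units. This residue is nonzero. Hence $\bar y_1,\dots,\bar y_l$ are algebraically independent over $\kappa(v_T)$.

A nonzero Laurent polynomial in $x_1,\dots,x_r$ over $K$ is a linear combination of distinct elements of $\Lambda$ with coefficients in $R^*$. By the independence just proved, its terms of least value cannot cancel. So the residue field of $v$ on $K(x_1,\dots,x_r)$ is the purely transcendental extension $\kappa(v_T)(\bar y_1,\dots,\bar y_l)$.

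The residue degree of a finite extension is at most its degree. By (6), $\operatorname{irr}(\kappa(v)/\kappa(v_T))\le c_1$. ∎

### 3.3. Proof of Theorem 3.1

We show that $\operatorname{irr}(\kappa(v)/\kappa(v_Z))\le c_1^{\dim X-\dim Z}$, where $c_1$ is the bound of Proposition 3.2. We use induction on $\dim X-\dim Z$. If it is zero, the contraction is birational and there is nothing to prove.

Otherwise, replace $X$ by a $\mathbb Q$-factorial generalised dlt model [BZ, Lemma 4.5], so that $X$ is klt. Then replace $X$ by a $\mathbb Q$-factorial terminalisation of $(X,0)$. The extracted divisors satisfy $A\le A_{X,0}\le1$, so the crepant boundary remains effective.

The general fibre over $Z$ is terminal and uniruled. So a $K_X$-MMP over $Z$ ends with a terminal Mori fibre space $X'\to T$. The CY structure passes to $X'$ with the same log discrepancies. It does not matter whether the divisor of $v$ is contracted along the way.

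Proposition 3.2 gives $\operatorname{irr}(\kappa(v)/\kappa(v_T))\le c_1$. The general fibre of $T\to Z$ is rationally connected, being dominated by that of $X'\to Z$. By (III), $T\to Z$ has a CY structure for which $v_T$ is $t$-admissible. Since $\dim T<\dim X$, the induction hypothesis and (4) finish the proof. ∎

### 3.4. The conclusion of Theorem B is optimal

Every variety $V$ with $\operatorname{irr}(V)=e$ occurs birationally in Theorem B, with $t=1/e$.

To see this, put $k=\dim V$. Write $\mathbb C(V)=\mathbb C(x_1,\dots,x_k)(y)$, with $y$ integral of degree $e$ over $\mathbb C[x_1,\dots,x_k]$. For large $m$, the minimal polynomial of $y$ defines a hypersurface $D$ of degree $em$ in $X=\mathbb P(1^{k+1},m)$. It avoids the vertex and has multiplicity at most $e$ everywhere. So $(X,\frac1eD)$ is lc, and $-(K_X+\frac1eD)$ is ample. Adding a general member of this ample class gives the required boundary $B$.

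Thus a set of varieties of fixed dimension occurs birationally in Theorem B, for some fixed $t>0$, if and only if its degrees of irrationality are bounded.
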